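\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Optimal Shapes for Higher Laplace Eigenvalues\\ in Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the theorem of Szeg\H o and Weinberger to higher eigenvalues. In every sufficiently large dimension $d$, the ball is the unique maximizer of the $(d+1)$-th non-trivial Neumann eigenvalue among all sets of given volume. More generally, for each fixed $m$ and large $d$, this holds for the first index at which the ball has eigenfunctions of angular degree $m$. No symmetry, regularity or closeness to the ball is assumed, and the inequality holds in quantitative form for densities. For Dirichlet boundary conditions, we show that the conjecture that two disjoint balls minimize the $(d+2)$-th eigenvalue is false in all sufficiently large dimensions.
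\end{abstract}

\section{Introduction}

A central question of spectral shape optimization is which sets make a given eigenvalue of the Laplacian extremal when only their volume is prescribed. For an open set $\Omega\subset\R^d$, $d\ge2$, the two classical problems are
\begin{equation}\label{CL}
\left\{\begin{aligned}-\Delta u&=\lambda u&&\text{in }\Omega,\\ u&=0&&\text{on }\partial\Omega,\end{aligned}\right.
\qquad\text{and}\qquad
\left\{\begin{aligned}-\Delta u&=\mu u&&\text{in }\Omega,\\ \partial_nu&=0&&\text{on }\partial\Omega,\end{aligned}\right.
\end{equation}
with eigenvalues $0<\lambda_1\le\lambda_2\le\dots$ and $0=\mu_0\le\mu_1\le\dots$. One wants to minimize $\lambda_k$ and to maximize $\mu_k$.

For $k=1$ the ball is optimal, by the theorems of Faber--Krahn and Szeg\H o--Weinberger \cite{Sz,We}. For $k=2$ two equal balls are optimal. This is the Krahn--Szeg\H o theorem in the Dirichlet case (see \cite{He}). In the Neumann case it is due to Bucur and Henrot \cite{BH}, after work on simply connected planar domains in \cite{GNP}. For $k\ge3$, candidates for optimal shapes come from computations, either by boundary variation \cite{AF,AO} or by the phase-field method of Garcke, H\"uttl, Kahle, Knopf and Laux \cite{GHKKL}, which is the starting point of the present paper. The Neumann model of \cite{GHKKL} is calibrated on the case $k=1$, and exact solutions with $k\ge3$ have not been available for comparison.

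Dirichlet minimizers are at least known to exist among quasi-open sets \cite{Bu,MP}. In the Neumann case even existence is an open problem for $k\ge3$, see \cite{BGH}. Bucur, Martinet and Oudet \cite{BMO} obtain maximizers after replacing sets by densities. Kr\"oger's bound \cite{Kr} applies to every $k$ but is not sharp, and the recent sharp inequality of \cite{HLT} concerns the harmonic mean of $\mu_1,\dots,\mu_d$. The result closest to ours is that of Anoop, Bobkov and Dr\'abek \cite{ABD}, who compare $\mu_{d+1}$ with its value on a ball or shell for domains with rotational symmetry of order four.

Our main goal is to solve the unrestricted Neumann problem for a sequence of higher indices. If $B$ is the unit ball and $d$ is sufficiently large, we prove that
\begin{equation}\label{intro}
\mu_{d+1}(B)=\max\bigl\{\mu_{d+1}(\Omega)\bigm|\Omega\subset\R^d\text{ open},\ |\Omega|=|B|\bigr\},
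\end{equation}
and that the maximizer is unique up to translations and null sets. The index $d+1$ is the first one at which $B$ has eigenfunctions of angular degree two, and we obtain the corresponding statement for every fixed degree $m$. To our knowledge, these are the first cases with $k\ge3$ in which an optimal set is identified, or even shown to exist. A restriction on the dimension is necessary, since \eqref{intro} is false in the plane.

The idea of the proof is as follows. As in Weinberger's argument, we use the eigenfunctions of the ball as test functions. For $m=1$ a translation makes them orthogonal to the constants. For $m\ge2$ there are far too many orthogonality conditions to be met in this way. We therefore give up orthogonality and estimate the resulting error by a Schur complement. In large dimensions, the harmonics of degree $m$ outnumber those of lower degree by a factor of order $d$. This makes the error a small fraction of the gain in Weinberger's argument, provided that the mass of $\Omega$ is concentrated in every direction. We obtain this concentration by showing that, for an almost optimal set, each of two separated parts would carry almost all of the available low eigenvalues.

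We also consider the Dirichlet problem. Antunes and Oudet \cite[Open Problem 11.5]{AO} conjectured that $\lambda_{d+2}$ is minimized by two disjoint balls whose radii have the ratio $j_{d/2,1}/j_{d/2-1,1}$. This extends the well-known planar conjecture for $\lambda_4$, see \cite{WK,He}. Dai and Zhao \cite{DZ} recently proved that this configuration is a local minimizer in every dimension, among smooth perturbations with two components. We show that it is not a global minimizer when $d$ is large.

Section~\ref{S2} contains the setting and the precise statements. The Neumann problem is treated in Section~\ref{S3}, and the Dirichlet counterexample is constructed in Section~\ref{S4}.

\section{Formulation of the problem}\label{S2}

\subsection{Shapes and densities}

By a \emph{density} we mean a measurable function $\rho:\R^d\to[0,1]$ with $\int\rho\dd x=|B|$. It defines a probability measure $\nu=|B|^{-1}\rho\dd x$. In the spirit of \cite{BH,BMO}, we set
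\[
\mu_k(\rho)=\inf_S\ \max_{0\ne u\in S}\frac{\int|\nabla u|^2\dd\nu}{\int u^2\dd\nu},
\qquad
\mathcal A(\rho)=\inf_{z\in\R^d}\frac1{|B|}\int|\rho-\mathbf 1_{B+z}|\dd x,
\]
where $S$ ranges over the $(k+1)$-dimensional spaces of bounded Lipschitz functions that embed injectively in $L^2(\nu)$. For an open set with $|\Omega|=|B|$, we define $\mu_k(\Omega)$ by the min-max formula in $H^1(\Omega)$. Then $\mu_k(\Omega)\le\mu_k(\mathbf 1_\Omega)$, with equality if $\Omega$ is bounded and Lipschitz. After rescaling, densities also cover the Neumann phase-field problems of \cite{GHKKL} in which the two coefficient functions coincide.

\subsection{Spherical harmonics}

We write $x=r\theta$ with $\theta$ in the unit sphere $\Sp$, which carries the uniform probability measure $\sigma$. The norm of $L^q(\sigma)$ is $\|\cdot\|_q$, and gradients of functions on $\Sp$ are tangential. Let $\HH_l$ be the space of spherical harmonics of degree $l$. It has eigenvalue $\kappa_l=l(l+d-2)$ and dimension $n_l\sim d^l/l!$ as $d\to\infty$. The projection onto $\HH_l$ is $\Pi_l$. Any orthonormal basis $(Y_i)$ of $\HH_l$ satisfies
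\begin{equation}\label{add}
\sum_iY_i(\theta)Y_i(\theta')=n_lZ_l(\theta\cdot\theta'),\qquad \sum_i|\nabla Y_i|^2=n_l\kappa_l,
\end{equation}
where $Z_l$ is a polynomial of degree $l$ with $Z_l(1)=1$. As a function of $\theta$, $Z_l(\theta\cdot\theta')$ has $L^2$ norm $n_l^{-1/2}$.

\paragraph{Notation.} We fix an integer $m\ge1$ and always assume that $d$ is large in terms of $m$. Positive constants $c,C$ depend only on $m$. We put $\ell=\log d$ and write $L$ for any quantity of the form $\ell^{C}$. The values of $c,C,L$ may change from line to line. The symbol $o(1)$ refers to $d\to\infty$ and is uniform in the density.

\medskip
We use two standard consequences of the logarithmic Sobolev inequality on the sphere \cite{MW}. The first is Herbst's concentration bound (see \cite[Ch.~5]{Le}): if $\Phi$ has mean zero and $|\nabla\Phi|\le M$, then for $s,t>0$,
\begin{equation}\label{herbst}
\int e^{s\Phi}\dd\sigma\le e^{s^2M^2/d},\qquad \sigma(|\Phi|>t)\le2e^{-dt^2/(4M^2)}.
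\end{equation}
The second is the hypercontractive estimate $\|Y\|_q\le(q-1)^{\kappa_l/(2d-2)}\|Y\|_2$ for $Y\in\HH_l$ and $q\ge2$, see \cite{Gr,MW}. It gives
\begin{equation}\label{hyper}
\|Y\|_q\le Cq^{l/2}\|Y\|_2\qquad\text{for }Y\in\HH_l,\quad l\le2m,\quad 2\le q\le d.
\end{equation}
Finally, the kernels $K_l=d^{-l/2}n_lZ_l$ satisfy
\begin{equation}\label{kernel}
|K_l(t)|+d^{-1/2}|K_l'(t)|\le C\bigl(1+\sqrt d\,|t|\bigr)^{l}\qquad\text{for }l\le2m.
\end{equation}
Indeed, $\|K_l(\theta_1)\|_2\le C$, and the law of $\sqrt d\,\theta_1$ has a density that is bounded below on $[-1,1]$, uniformly in $d$. Hence $K_l$ has bounded coefficients as a polynomial in $\sqrt d\,t$.

\subsection{The main results}

Let $k_m=n_0+\dots+n_{m-1}$, so that $k_1=1$, $k_2=d+1$ and $k_3=d(d+3)/2$.

\begin{Thm}[The ball maximizes higher Neumann eigenvalues]\label{ThmN}
For every $m\ge1$ there are $d_m\in\mathbb N$ and $c_m>0$ such that, for all $d\ge d_m$ and all densities $\rho$ on $\R^d$,
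\[
\mu_{k_m}(\rho)\le\mu_{k_m}(B)-c_m\,\mathcal A(\rho)^2 .
\]
\end{Thm}

Taking $\rho=\mathbf 1_\Omega$ and rescaling, we obtain the statement for sets.

\begin{Cor}
If $d\ge d_m$, every non-empty open set $\Omega\subset\R^d$ of finite measure satisfies
$|\Omega|^{2/d}\mu_{k_m}(\Omega)\le|B|^{2/d}\mu_{k_m}(B)$. In case of equality, $\Omega$ is a ball up to a null set.
\end{Cor}

As usual, $j_{\alpha,1}$ denotes the first positive zero of the Bessel function $J_\alpha$.

\begin{Thm}[Two balls do not minimize $\lambda_{d+2}$]\label{ThmD}
Let $\Omega_0\subset\R^d$ be the disjoint union of two balls with radii $j_{d/2,1}$ and $j_{d/2-1,1}$. For all sufficiently large $d$ there is a union $\Omega$ of two overlapping ellipsoids with
$|\Omega|=|\Omega_0|$ and $\lambda_{d+2}(\Omega)<\lambda_{d+2}(\Omega_0)$.
\end{Thm}

\begin{Rem}
(a) For $d=2$ the disc has $|B|\mu_3(B)\approx29.3$, whereas three equal discs give about $31.9$. Thus Theorem~\ref{ThmN} does not hold in all dimensions.

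(b) We do not determine the smallest admissible dimension in either theorem. In particular, Theorem~\ref{ThmD} leaves the planar conjecture for $\lambda_4$ open.
\end{Rem}

\section{Analysis of the Neumann problem}\label{S3}

In this section we abbreviate $k=k_m$, $\kappa=\kappa_m$, $H=\HH_m$ and $E=\HH_0\oplus\dots\oplus\HH_{m-1}$. Thus $\dim E=k\le Cd^{m-1}$. Quadratic forms on these spaces are identified with symmetric matrices by the scalar product of $L^2(\sigma)$, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.

\subsection{The ball and its eigenfunctions}

Let $\mu$ be the smallest Neumann eigenvalue of $B$ with eigenfunctions of the form $g(r)Y(\theta)$, $Y\in H$. We normalize $g(1)=1$. Following Weinberger \cite{We}, we put $g=1$ on $(1,\infty)$. We further define
\[
W=(g')^2+\Bigl(\frac{\kappa}{r^2}-\mu\Bigr)g^2,\qquad \omega(r)=\min\{|r-1|,1\},
\]
and note that $\int_BW\dd x=0$.

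\begin{Lem}\label{profile}
It holds that $\mu=\mu_k(B)$, $c\le\mu-\kappa\le C$, $0\le g'\le C$, and $r^m\le g\le\min\{1,Cr\}$ on $[0,1]$. Moreover,
\begin{equation}\label{Wup}
|g^2r^{-2}-1|+|g^2-1|+d^{-1}|W-W(1)|\le C\omega .
\end{equation}
The function $W(1)-W$ has the sign of $r-1$, and
\begin{equation}\label{Wlow}
|W-W(1)|\ge cd\,\omega\quad\text{for }r\ge\tfrac12,\qquad |W-W(1)|\ge c\quad\text{for }r\le\tfrac12 .
\end{equation}
\end{Lem}

\begin{proof}
The test function $r^mY$ gives $\kappa<\mu\le m(d+2m)\le\kappa+C$. The lowest eigenvalue of angular degree $l$ increases strictly with $l$. Every other eigenvalue of that degree has a radial profile with a zero in $(0,1)$, so it exceeds $\lambda_1(B)\ge(d-2)^2/4>\mu$. Hence $\mu=\mu_k(B)$.

On $[0,1]$, the function $r^{d-1}g'$ vanishes at both endpoints. Its derivative $r^{d-1}(\kappa r^{-2}-\mu)g$ is first positive and then negative. Thus $g'\ge0$ and $g\le1$. Integrating from $r=1$ also shows that $g'\le C(1-r)$ for $1-1/d\le r\le1$.

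If $j_i>d/2$ are the positive zeros of $J_{d/2+m-1}$, then $r^{-m}g$ is a multiple of $\prod_i(1-\mu r^2/j_i^2)$, and $\sum_ij_i^{-2}=1/(2d+4m)$, see \cite[Ch.~15]{Wa}. Therefore $r^{-m}g$ is decreasing and lies between $1$ and $e^m$. In particular, $g'\le mg/r\le C$. From $\int_BW\dd x=0$ we get
\[
(\mu-\kappa)|B|\ge\kappa\int_Br^{2m}(r^{-2}-1)\dd x\ge c|B|.
\]
The remaining claims follow from these bounds and the identity
\[
W-W(1)=(g')^2+\kappa(r^{-2}-1)g^2+(\mu-\kappa)(1-g^2).\qedhere
\]
\end{proof}

For the rest of this section, we fix a density $\rho$ and a number $\gamma\in[0,1]$ such that
\begin{equation}\label{hyp}
\mu_k(\rho)\ge\mu-\gamma .
\end{equation}
Our aim is to prove $\mathcal A(\rho)^2\le C\gamma$. We use \eqref{hyp} only through the following consequence.
\begin{itemize}
\item[\textbf{(A)}] The form $Q(u)=\int\bigl(|\nabla u|^2-(\mu-\gamma)u^2\bigr)\dd\nu$ is not negative definite on any $(k+1)$-dimensional space of bounded Lipschitz functions.
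\end{itemize}
For $Y\in E\oplus H$ and any choice of the origin, $gY$ is bounded and Lipschitz. With $V=W+\gamma g^2$, we have
\begin{equation}\label{integrand}
|\nabla(gY)|^2-(\mu-\gamma)(gY)^2=g^2r^{-2}\bigl(|\nabla Y|^2-\kappa Y^2\bigr)+VY^2 .
\end{equation}
By Lemma~\ref{profile}, $|V(1)|\le C$ and $|V-V(1)|\le Cd\,\omega$.

\subsection{Concentration of almost optimal densities}

We first show that $\nu$ is concentrated in a thin slab in every direction. Bounding eigenvalues by means of separated sets is a classical device, see \cite{CGY,CM}. Here it will be combined with a count of the negative directions of $Q$ near a single set. Let
\[
\eta=d^{-1/2},\qquad\delta=\ell^7\eta,\qquad\tau=d^{-m-2},
\]
and let $A^s$ denote the closed $s$-neighborhood of a set $A$.

\begin{Def}
A closed set $A\subset\R^d$ is \emph{isolated} if $\nu(A)\ge e^{-\ell^3}$ and $\nu(A^\eta\setminus A)\le\nu(A)/\ell$. It \emph{splits} if there are $e\in\Sp$ and $t\in\R$ such that both $A\cap\{x\cdot e\le t\}$ and $A\cap\{x\cdot e\ge t+\delta\}$ have $\nu$-measure at least $\tau\nu(A)$.
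\end{Def}

For an isolated set we put $\chi_A=(1-\dist(\cdot,A)/\eta)_+$. Then
\begin{equation}\label{cutoff}
Q(\chi_A)\le(d/\ell-\mu+\gamma)\,\nu(A)<0 .
\end{equation}
Let $\nu_A$ be the normalized restriction of $\nu$ to $A$. The function $z\mapsto\int(|x-z|-|x|)\dd\nu_A$ is coercive and of class $C^1$. We call a minimizer a \emph{center} of $A$. If the origin is a center, then $\int\theta\dd\nu_A=0$.

\begin{Lem}\label{core}
Let $A$ be an isolated set that does not split, with center at the origin.
\begin{enumerate}
\item[\textup{(a)}] For all $e\in\Sp$, it holds that $\nu_A(|e\cdot\theta|>6\delta)\le3\tau$.
\item[\textup{(b)}] $Q$ is negative definite on a space of dimension larger than $k/2$, consisting of bounded Lipschitz functions supported in $A^\eta$.
\end{enumerate}
\end{Lem}

\begin{proof}
\textit{Step 1: Proof of (a).}
Let $t_e$ be a median of $x\cdot e$ under $\nu_A$. Since $A$ does not split, $\nu_A(|x\cdot e-t_e|\ge\delta)\le2\tau$. Applying this to the coordinate directions, we find $z\in\R^d$ such that $|x-z|\le\sqrt d\,\delta$ outside a set of measure $2d\tau$. If $|z|>2\sqrt d\,\delta$, then $\theta\cdot z\ge|z|/3$ outside this set, which contradicts $\int\theta\dd\nu_A=0$. Hence $|x|\le3\sqrt d\,\delta$ outside this set.

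If $t_e>2\delta$, then $e\cdot\theta\ge1/(3\sqrt d)$ outside a set of measure $(2d+2)\tau$, which is again a contradiction. In the same way $t_e\ge-2\delta$, and so $\nu_A(|x\cdot e|>3\delta)\le2\tau$. Since $\rho\le1$, we also have $\nu_A(r<\frac12)\le2^{-d}e^{\ell^3}\le\tau$. This proves (a).

\textit{Step 2: It holds that $\int\omega\dd\nu_A\le C/\ell$.}
Consider the form $q(Y)=Q(\chi_AgY)/\nu(A)$. If $Y_i$ runs through an orthonormal basis of $H$ or of $E$, then \eqref{add} and Lemma~\ref{profile} bound $\sum_i|\nabla(\chi_AgY_i)|^2$ pointwise by $Cdn_m$ or by $Cdk$, respectively. As $A$ is isolated, \eqref{integrand} gives
\[
\tr(q|_H)\le n_m\Bigl(\int V\dd\nu_A+Cd/\ell\Bigr).
\]
On the other hand, $q|_H\ge-\mu(G+G')$. Here $G(Y)=\int g^2Y^2\dd\nu_A$, and the contribution $G'\ge0$ of $A^\eta\setminus A$ has trace at most $n_m/\ell$. By \eqref{add}, \eqref{kernel} and (a),
\[
\|G\|_\HS^2\le d^m\iint K_m(\theta\cdot\theta')^2\dd\nu_A\dd\nu_A\le Ld^m .
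\]
By (A), $q|_H$ has at most $k$ negative eigenvalues. Consequently,
\[
\tr(q|_H)\ge-\mu\bigl(\sqrt k\,\|G\|_\HS+n_m/\ell\bigr)\ge-Cdn_m/\ell .
\]
It follows that $\int(W(1)-W)\dd\nu_A\le Cd/\ell$. The bound $\rho\le1$ gives $\int_{r<1}\omega\dd\nu_A\le d^{-1/2}+e^{\ell^3-\sqrt d}$. Now \eqref{Wup} and \eqref{Wlow} yield the claim.

\textit{Step 3: Proof of (b).}
By Step 2, $\nu_A(r>1+\ell^{-1/2})\le C\ell^{-1/2}$. Using $\rho\le1$ once more, we obtain for every Borel set $\Sigma\subset\Sp$,
\begin{equation}\label{transfer}
\nu_A(\theta\in\Sigma)\le C\ell^{-1/2}+\exp\bigl(d\ell^{-1/2}+\ell^3\bigr)\,\sigma(\Sigma).
\end{equation}
Let $Y_1,\dots,Y_p$ be orthonormal eigenvectors for the non-negative eigenvalues of $q|_E$, and set
\[
P=\frac1{kd}\sum_{i=1}^p\bigl(|\nabla Y_i|^2-\kappa Y_i^2\bigr).
\]
Since $\kappa-\kappa_{m-1}\ge d/2$, the mean $\overline P$ of $P$ is at most $-p/(2k)$. Moreover, $P$ is a polynomial of degree at most $2m$, and $|P|\le C$ on $\Sp$ by \eqref{add}. Bernstein's inequality on great circles gives $|\nabla P|\le C$. By \eqref{herbst}, the set $\{|P-\overline P|>\ell^{-1/8}\}$ has $\sigma$-measure at most $2\exp(-cd\ell^{-1/4})$. Hence \eqref{transfer} implies $\int P\dd\nu_A=\overline P+o(1)$. Using \eqref{integrand}, \eqref{Wup} and Step 2, we conclude that
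\[
0\le\frac1{kd}\sum_{i=1}^pq(Y_i)\le\int\Bigl(\frac{g^2}{r^2}P+\frac{|V|}d\Bigr)\dd\nu_A+\frac C\ell\le-\frac p{2k}+o(1).
\]
Thus $p<k/2$, and $q|_E$ has more than $k/2$ negative eigenvalues.
\end{proof}

\begin{Lem}\label{nosplit}
The set $\R^d$ does not split.
\end{Lem}

\begin{proof}
If $A$ is closed and $\nu(A)\ge e^{-\ell^3}$, then one of the sets $A^{i\eta}$ with an integer $0\le i\le2\ell^4$ is isolated. Otherwise the total mass would be at least $e^{-\ell^3}(1+1/\ell)^{2\ell^4}>1$.

We build a binary tree of isolated sets with root $\R^d$ and depth at most $n=1+\lceil\log_2(k+1)\rceil\le C\ell$. Whenever a node of depth less than $n$ splits, we enlarge its two parts as above and take these as its children. This is possible because all masses are at least $\tau^n\ge e^{-C\ell^2}$. If neither of two nodes descends from the other, then their distance is at least $\delta-4n\ell^4\eta>2\eta$, so their $\eta$-neighborhoods are disjoint.

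Suppose that the root splits. If the subtree starting at one of its children were complete, it would have $2^{n-1}\ge k+1$ leaves, contradicting (A) and \eqref{cutoff}. So each of the two subtrees contains a node that does not split. Applying Lemma~\ref{core}(b) to both nodes, each with its own center, we find more than $k$ negative directions of $Q$. This contradicts (A).
\end{proof}

\subsection{The sharp inequality}

From now on the origin is a center of $\R^d$, so that $\int\theta\dd\nu=0$. The gain in Weinberger's argument is
\[
D=-\int W\dd\nu=\frac1{|B|}\int|W-W(1)|\,|\rho-\mathbf 1_B|\dd x .
\]
The two expressions agree by Lemma~\ref{profile}, since $\int_BW\dd x=0$ and $\int(\rho-\mathbf 1_B)\dd x=0$. Using $|B|^{-1}\mathrm dx=\mathrm d(r^d)\dd\sigma$, we introduce
\[
f(\theta)=\int_0^2\rho(r\theta)\dd(r^d),\qquad
F(\theta)=1+\int_0^\infty\rho(r\theta)\dd(r^d),\qquad
\eps=\frac1{|B|}\int\omega\,|\rho-\mathbf 1_B|\dd x .
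\]
By Lemma~\ref{nosplit}, Lemma~\ref{core}(a) and \eqref{herbst}, we have for all $e\in\Sp$,
\begin{equation}\label{tail}
\int_{|e\cdot\theta|>6\delta}F\dd\sigma\le4\tau,\qquad\text{and hence}\qquad
\int\bigl(1+\sqrt d\,|e\cdot\theta|\bigr)^{2m+1}F\dd\sigma\le L .
\end{equation}

\begin{Lem}\label{deficit}
It holds that
\[
\mathcal A(\rho)^2+\int(f\log f-f+1)\dd\sigma\le CD,\qquad \eps\le CD/d+C\min\{D,2^{-d}\}.
\]
\end{Lem}

\begin{proof}
The bound on $\eps$ follows from \eqref{Wlow}. In the variable $v=r^d$, \eqref{Wlow} also shows that $|W-W(1)|$ is at least $c(1-v)$ for $v\le1$, and at least $c\min\{\log v,d\}$ for $v\ge1$. These weights increase with the distance from $v=1$. Hence a ray with $f\ge1$ contributes at least $c\int_1^f\log v\dd v=c(f\log f-f+1)$ to $D$. A ray with $f\le1$ contributes at least $c(1-f)^2\ge c(f\log f-f+1)$. Similarly, $\alpha=\nu(r>1)$ satisfies $D\ge c\int_1^{1+\alpha}\log v\dd v\ge c\alpha^2$, and $\mathcal A(\rho)\le2\alpha$.
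\end{proof}

The error caused by the lack of orthogonality will be measured by
\[
X=\sum_{j=2}^{2m}d^{-j/2}\|\Pi_jf\|_2^2 .
\]

\begin{Lem}\label{schur}
It holds that $D\le L\sqrt d$ and $D\le2\gamma+C\sqrt d\,X$.
\end{Lem}

\begin{proof}
For $h\in L^1(\sigma)$ we use the seminorm given by
\begin{equation}\label{semi}
[h]^2=\sum_{j=0}^{2m}d^{-j/2}\|\Pi_jh\|_2^2=\sum_{j=0}^{2m}\iint K_j(\theta\cdot\theta')h(\theta)h(\theta')\dd\sigma\dd\sigma .
\end{equation}

\textit{Step 1: Comparison with the ball.}
On $E\oplus H$ we write $M(Y)=Q(gY)$ as $M=M^0+R$, where $M^0$ is the corresponding form for $\rho=\mathbf 1_B$. By \eqref{integrand} and Lemma~\ref{profile}, $M^0$ is block diagonal with respect to the spaces $\HH_l$, with $M^0\le-d/2$ on $E$ and $M^0\ge0$ on $H$. Moreover,
\[
R(Y)=\int\Bigl(a\,\bigl(|\nabla Y|^2-\kappa Y^2\bigr)+b\,Y^2\Bigr)\dd\sigma,
\]
where $a(\theta)$ and $b(\theta)$ are the integrals of $g^2r^{-2}(\rho-\mathbf 1_B)$ and $V(\rho-\mathbf 1_B)$ along the ray, with respect to $\mathrm d(r^d)$. We decompose
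\[
a=(f-1)+h_1,\qquad b=V(1)(f-1)+d\,h_2,\qquad N^2=[f-1]^2+[h_1]^2+[h_2]^2 .
\]
By \eqref{Wup}, $|h_i|\le CF$ and $\|h_i\|_1\le C\eps$. We claim that the block of $R$ between $\HH_l$ and $\HH_{l'}$ satisfies
\begin{equation}\label{blocks}
\|R_{ll'}\|_\HS^2\le Cd^{2+(l+l')/2}N^2\qquad\text{for }l,l'\le m .
\end{equation}
For $Y\in\HH_l$ and $Y'\in\HH_{l'}$, we have $2\nabla Y\cdot\nabla Y'=(\Delta_{\Sp}+\kappa_l+\kappa_{l'})(YY')$, and $YY'$ has degree at most $2m$. Hence $R(Y,Y')=\int hYY'\dd\sigma$ with
\[
h=\sum_{j=0}^{2m}\Pi_j\Bigl(\bigl(\tfrac12(\kappa_l+\kappa_{l'}-\kappa_j)-\kappa\bigr)a+b\Bigr),\qquad[h]\le CdN .
\]
By \eqref{add} and the Funk--Hecke formula,
\[
\|R_{ll'}\|_\HS^2=\sum_{j=0}^{2m}\Bigl(n_ln_{l'}\int (Z_lZ_{l'}Z_j)(\theta_1)\dd\sigma\Bigr)\|\Pi_jh\|_2^2 .
\]
H\"older's inequality and \eqref{hyper} bound the bracket by $C(n_ln_{l'}/n_j)^{1/2}\le Cd^{(l+l'-j)/2}$. This proves \eqref{blocks}.

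\textit{Step 2: It holds that $D\le\gamma+C\sqrt d\,N^2$.}
Let $E'\subset E$ be spanned by the eigenvectors of $M_{EE}$ with eigenvalue at most $-d/4$, and let $p=k-\dim E'$. On the orthogonal complement of $E'$ in $E$ we have $R\ge d/4$, so $\sqrt p\le4\|R_{EE}\|_\HS/d$. By (A), $M$ has at most $k$ negative eigenvalues on $E'\oplus H$. Hence the Schur complement
\[
S=M_{HH}+M_{HE'}(-M_{E'E'})^{-1}M_{E'H}
\]
has at most $p$ negative eigenvalues. As $S\ge M_{HH}\ge R_{HH}$, we get $\tr S\ge-\sqrt p\,\|R_{HH}\|_\HS$. Since $M_{EH}=R_{EH}$, it follows from \eqref{blocks} that
\[
-\tr M_{HH}\le\frac4d\Bigl(\|R_{EH}\|_\HS^2+\|R_{EE}\|_\HS\|R_{HH}\|_\HS\Bigr)\le Cd^{m+1/2}N^2 .
\]
On the other hand, \eqref{add} and \eqref{integrand} give $\tr M_{HH}=n_m\int V\dd\nu\le n_m(\gamma-D)$. This proves the claim.

\textit{Step 3: Estimate of $N$.}
By \eqref{kernel}, \eqref{tail} and \eqref{semi}, we have $N^2\le L$. Hence $D\le L\sqrt d$. Splitting the double integral in \eqref{semi} at $|\theta\cdot\theta'|=6\delta$, we also find
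\[
[h_i]^2\le L\eps^2+Cd^m\tau\eps=L\eps^2+Cd^{-2}\eps .
\]
Since $\nu(r>2)\le\eps$ and $\int\theta\dd\nu=0$, we have $\|\Pi_0(f-1)\|_2\le\eps$ and $\|\Pi_1f\|_2^2=d\,|\int f\theta\dd\sigma|^2\le d\eps^2$. Altogether,
\[
\sqrt d\,N^2\le\sqrt d\,X+Cd\eps^2+Cd^{-3/2}\eps .
\]
By Lemma~\ref{deficit}, the last two terms are at most $CD\,(D/d+d2^{-d}+d^{-3/2})=o(1)D$. They can thus be absorbed in the estimate of Step~2.
\end{proof}

It remains to show that the error is of smaller order than the gain. Here it is essential that $X$ contains no term of degree one.

\begin{Lem}\label{small}
With $\beta=1/(8m)$, it holds that $\sqrt d\,X\le Cd^{-\beta/2}D$.
\end{Lem}

\begin{proof}
We have $X=\int f\Phi\dd\sigma$, where
\[
\Phi(\theta)=\sum_{j=2}^{2m}d^{-j/2}\Pi_jf(\theta)=\sum_{j=2}^{2m}\int K_j(\theta\cdot\theta')f(\theta')\dd\sigma(\theta')
\]
has mean zero. By \eqref{kernel} and \eqref{tail}, $|\Phi|\le L$. For a unit tangent vector $e$ at $\theta$, H\"older's inequality likewise gives
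\[
|e\cdot\nabla\Phi(\theta)|\le C\int\bigl(1+\sqrt d\,|\theta\cdot\theta'|\bigr)^{2m}\sqrt d\,|e\cdot\theta'|\,F(\theta')\dd\sigma(\theta')\le L .
\]
We apply Young's inequality $fu\le f\log f-f+e^u$ to $u=s\Phi-\log\int e^{s\Phi}\dd\sigma$. The logarithm is non-negative and $\int f\dd\sigma\le1$, so Lemma~\ref{deficit} yields
\begin{equation}\label{young}
sX\le CD+\log\int e^{s\Phi}\dd\sigma\qquad\text{for all }s>0 .
\end{equation}
We use this twice. First, the choice $s=d^{3/4}$, together with \eqref{herbst} and $D\le L\sqrt d$, gives $X\le Ld^{-1/4}$.

Next, $\|\Pi_jf\|_2\le d^{j/4}\sqrt X$ and \eqref{hyper} imply
\begin{equation}\label{moments}
\|\Phi\|_q\le C\sqrt X\,\sum_{j=2}^{2m}\bigl(q/\sqrt d\,\bigr)^{j/2}\qquad\text{for }2\le q\le d .
\end{equation}
For $q\le d^{1/2+\beta}$, the right-hand side is at most $Ld^{-1/8+(m-1)\beta}q/\sqrt d=Ld^{-1/2-\beta}q$. For larger $q$, the same bound on $\|\Phi\|_q$ follows from $|\Phi|\le L$. We now take $s=d^{(1+\beta)/2}$. Then $\|2s\Phi\|_q\le o(1)\,q$ uniformly in $q\ge1$, and the exponential series gives $\int e^{2s|\Phi|}\dd\sigma\le2$. Using $e^t\le1+t+\frac12t^2e^{|t|}$ and \eqref{moments} with $q=4$, we obtain
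\[
\log\int e^{s\Phi}\dd\sigma\le s^2\|\Phi\|_4^2\le Cs^2X/d\le sX/2 .
\]
Hence \eqref{young} gives $sX\le CD$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmN}]
Under the assumption \eqref{hyp}, Lemmas~\ref{schur} and~\ref{small} give $D\le4\gamma$. Thus $\mathcal A(\rho)^2\le C\gamma$ by Lemma~\ref{deficit}.

Now let $\rho$ be any density. If $\mu_k(\rho)\ge\mu$, we take $\gamma=0$. Then $D=0$, so $\rho$ is the indicator function of a unit ball and $\mu_k(\rho)=\mu$. If $\mu-1\le\mu_k(\rho)<\mu$, we take $\gamma=\mu-\mu_k(\rho)$. If $\mu_k(\rho)<\mu-1$, the assertion follows from $\mathcal A(\rho)\le2$.
\end{proof}

\section{A counterexample in the Dirichlet case}\label{S4}

We push the two balls into each other. This saves volume, but it couples their eigenfunctions. In large dimensions the coupling is much weaker than the saving, and it can be compensated by stretching the union slightly along its axis.

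\begin{proof}[Proof of Theorem~\ref{ThmD}]
Let $R_1=j_{d/2,1}$ and $R_2=j_{d/2-1,1}$, so that $\lambda_{d+2}(\Omega_0)=1$. The expansion $j_{\alpha,1}=\alpha+c\alpha^{1/3}+O(\alpha^{-1/3})$ (see \cite[\S10.21]{DLMF}) gives $R_2\sim d/2$ and $R_1-R_2\to1$. In particular, $(R_1/R_2)^d\le C$. We set
\[
a=\ell R_2/\sqrt d,\qquad\zeta=e^{-\ell^2/8},\qquad B_1=B_{R_1}(0),\qquad B_2=B_{R_2}(ae_1),
\]
and note that $\zeta$ decays faster than any power of $d$.

Let $u_0=\phi_0(r)$ and $u_j=\phi_1(r)\theta_j$, $1\le j\le d$, be the first $d+1$ Dirichlet eigenfunctions of $B_1$, with $\phi_0'(R_1)=\phi_1'(R_1)=-1$. Let $v$ be the first eigenfunction of $B_2$, with $\partial_nv=-1$. All of them are extended by zero. The eigenvalue of $u_0$ is $R_2^2/R_1^2$, and all the others equal $1$. Rellich's identity $2\lambda\int u^2=\int_{\partial\Omega}(x\cdot n)|\partial_nu|^2$ gives
\begin{equation}\label{rellich}
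\int|\nabla u_0|^2\dd x=\frac d2|B_1|,\qquad\int|\nabla u_j|^2\dd x=\frac12|B_1|,\qquad\int|\nabla v|^2\dd x=\frac d2|B_2| .
\end{equation}
We write $q_0(u)=\int(|\nabla u|^2-u^2)\dd x$.

\textit{Step 1: It holds that $|B_1\cap B_2|\ge c\,\zeta\ell^{-1}|B_1|$.}
The intersection contains the cap $\{|x|<R_2,\ x_1>a/2\}$. For the uniform distribution on $B_{R_2}(0)$, the variable $t=\sqrt d\,x_1/R_2$ has density at least $c(1-t^2/d)^{(d-1)/2}$. This is at least $c\zeta$ on $[\ell/2,\ell/2+1/\ell]$.

\textit{Step 2: It holds that}
\begin{equation}\label{coupling}
|q_0(u_0,v)|\le C\ell\zeta|B_1|,\qquad|q_0(u_1,v)|\le C\ell^2d^{-1/2}\zeta|B_1| .
\end{equation}
Green's formula on $B_2$ gives $q_0(u_i,v)=-\int_{\partial B_2}u_i$. By Bessel's equation, the positive function $r^{(d-1)/2}\phi_i$ is first convex and increasing, and then concave. It therefore lies below its tangent at $R_1$, that is,
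\[
0\le\phi_i(r)\le(R_1-r)(R_1/r)^{(d-1)/2}\qquad\text{for }0<r\le R_1 .
\]
On $\partial B_2$ we write $x=ae_1+R_2\xi$ with $\xi\in\Sp$ and $\xi_1=-(\ell/2+y)/\sqrt d$. Then $|y|\le2\sqrt d$ and
\[
r^2=R_2^2(1-2\ell y/d),\qquad x_1=R_2(\ell/2-y)/\sqrt d .
\]
Consequently,
\[
|R_1-r|\le C(1+\ell|y|),\qquad|\theta_1|\le C\frac{\ell+|y|}{\sqrt d},\qquad\Bigl(\frac{R_1}r\Bigr)^{(d-1)/2}\le Ce^{\ell y/2+\ell^2y^2/d}.
\]
For uniformly distributed $\xi$, the density of $y$ is at most $C(1-\xi_1^2)^{(d-3)/2}\le Ce^{-(\ell/2+y)^2/2}$. Its product with the last exponential is at most $C\zeta e^{-y^2/4}$. As the area of $\partial B_2$ is $d|B_2|/R_2\le C|B_1|$, integration in $y$ gives \eqref{coupling}.

\textit{Step 3: Stretching.}
We put $s=\zeta/\ell^2$, $c_1=1-(d+1)s$ and $c_2=\dots=c_d=1+s$, and define
\[
q_s(u)=\int\Bigl(\sum_{i=1}^dc_i|\partial_iu|^2-u^2\Bigr)\dd x .
\]
For $j\ge1$, the Fourier transform of $u_j$ is the $j$-th coordinate times a radial function. Hence $\int|\partial_iu_j|^2\dd x=\frac{1+2\delta_{ij}}{d+2}\int|\nabla u_j|^2\dd x$. For $u_0$ and $v$, which are radial, only the mean value $1-2s/d$ of the $c_i$ enters. With \eqref{rellich} we obtain
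\[
q_s(u_0)\le-|B_1|,\qquad q_s(u_1)=-s|B_1|,\qquad q_s(v)=-s|B_2|,\qquad q_s(u_j)=0\quad(j\ge2).
\]
By parity, all mixed terms vanish except $q_s(u_0,v)$ and $q_s(u_1,v)$. These differ from the terms in \eqref{coupling} by at most $(d+1)s\int|\nabla u_i||\nabla v|\dd x$. For $i=0$, this integral is at most $Cd|B_1|$.

For $i=1$, we split the integral at $x_1=a/2$. Note that $|\nabla u_1|^2$ is bounded by the radial function $\sum_{j\ge1}|\nabla u_j|^2$. By \eqref{herbst}, the half-space $\{x_1>a/2\}$ contains at most the fraction $2e^{-c\ell^2}$ of each concentric sphere in $B_1$. The same is true for $\{x_1<a/2\}$ and $B_2$. By the Cauchy--Schwarz inequality, the integral is thus at most $Cde^{-c\ell^2}|B_1|$. In summary,
\[
q_s(u_0,v)=o(\sqrt s)\,|B_1|,\qquad q_s(u_1,v)=o(s)\,|B_1| .
\]
Therefore the matrix of $q_s$ with respect to $u_0,u_1,v$ is negative definite. It follows that $q_s\le0$ on the $(d+2)$-dimensional span of $u_0,\dots,u_d,v$.

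Let $\Omega'$ be the image of $B_1\cup B_2$ under $\operatorname{diag}(c_1^{-1/2},\dots,c_d^{-1/2})$. The min-max principle gives $\lambda_{d+2}(\Omega')\le1$. The determinant of this map is $1+s+O(d^2s^2)\le1+2s$. By Step~1 and $s=o(\zeta/\ell)$,
\[
|\Omega'|\le(1+2s)\bigl(|B_1|+|B_2|-c\,\zeta\ell^{-1}|B_1|\bigr)<|\Omega_0| .
\]
Dilating $\Omega'$ to the volume of $\Omega_0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\footnotesize
\bibitem{ABD} T.~V. Anoop, V. Bobkov and P. Dr\'abek, \emph{Szeg\H o--Weinberger type inequalities for symmetric domains with holes}, SIAM J. Math. Anal., 54 (2022).
\bibitem{AF} P.~R.~S. Antunes and P. Freitas, \emph{Numerical optimization of low eigenvalues of the Dirichlet and Neumann Laplacians}, J. Optim. Theory Appl., 154 (2012).
\bibitem{AO} P.~R.~S. Antunes and \'E. Oudet, \emph{Numerical results for extremal problem for eigenvalues of the Laplacian}, in Shape Optimization and Spectral Theory, A. Henrot, ed., De Gruyter, 2017, Ch.~11.
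\bibitem{Bu} D. Bucur, \emph{Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian}, Arch. Ration. Mech. Anal., 206 (2012).
\bibitem{BGH} D. Bucur, A. Gentile and A. Henrot, \emph{Quantitative Kr\"oger inequalities for Neumann eigenvalues of convex domains}, arXiv:2604.13246.
\bibitem{BH} D. Bucur and A. Henrot, \emph{Maximization of the second non-trivial Neumann eigenvalue}, Acta Math., 222 (2019).
\bibitem{BMO} D. Bucur, E. Martinet and \'E. Oudet, \emph{Maximization of Neumann eigenvalues}, Arch. Ration. Mech. Anal., 247 (2023).
\bibitem{CGY} F.~R.~K. Chung, A. Grigor'yan and S.-T. Yau, \emph{Upper bounds for eigenvalues of the discrete and continuous Laplace operators}, Adv. Math., 117 (1996).
\bibitem{CM} B. Colbois and D. Maerten, \emph{Eigenvalues estimate for the Neumann problem of a bounded domain}, J. Geom. Anal., 18 (2008).
\bibitem{DZ} G. Dai and L. Zhao, \emph{Local minimizers of higher Dirichlet eigenvalues}, arXiv:2611.38627.
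\bibitem{GHKKL} H. Garcke, P. H\"uttl, C. Kahle, P. Knopf and T. Laux, \emph{Phase-field methods for spectral shape and topology optimization}, ESAIM Control Optim. Calc. Var., 29 (2023), Paper No.~10.
\bibitem{GNP} A. Girouard, N. Nadirashvili and I. Polterovich, \emph{Maximization of the second positive Neumann eigenvalue for planar domains}, J. Differential Geom., 83 (2009).
\bibitem{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math., 97 (1975).
\bibitem{HLT} Y. He, Y. Li and Q. Tang, \emph{A proof of the Ashbaugh--Benguria conjecture for reciprocal sums of Neumann eigenvalues}, arXiv:2606.08271.
\bibitem{He} A. Henrot, \emph{Extremum Problems for Eigenvalues of Elliptic Operators}, Birkh\"auser, 2006.
\bibitem{Kr} P. Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal., 106 (1992).
\bibitem{Le} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.
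\bibitem{MP} D. Mazzoleni and A. Pratelli, \emph{Existence of minimizers for spectral problems}, J. Math. Pures Appl., 100 (2013).
\bibitem{MW} C.~E. Mueller and F.~B. Weissler, \emph{Hypercontractivity for the heat semigroup for ultraspherical polynomials and on the $n$-sphere}, J. Funct. Anal., 48 (1982).
\bibitem{DLMF} F.~W.~J. Olver et al., eds., \emph{NIST Handbook of Mathematical Functions}, Cambridge Univ. Press, 2010.
\bibitem{Sz} G. Szeg\H o, \emph{Inequalities for certain eigenvalues of a membrane of given area}, J. Rational Mech. Anal., 3 (1954).
\bibitem{Wa} G.~N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge Univ. Press, 1944.
\bibitem{We} H.~F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal., 5 (1956).
\bibitem{WK} S.~A. Wolf and J.~B. Keller, \emph{Range of the first two eigenvalues of the Laplacian}, Proc. Roy. Soc. London Ser. A, 447 (1994).
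\end{thebibliography}

\end{document}
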